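\documentclass[12pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\BC{\mathbb C}
\def\BZ{\mathbb Z}
\def\BQ{\mathbb Q}
\def\BF{\mathbb F}
\def\CL{\mathcal L}
\def\fm{\mathfrak m}
\def\ve{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[$A$-polynomials and character rings of knots]{Factors of $A$-polynomials and singularities of character varieties of knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 {\em Mathematics Classification:} Primary 57K31. Secondary 57K10, 14B05, 19C20.}

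\begin{abstract}
We determine the irreducible factors of $A$-polynomials of knots in $S^3$. A plane curve other than $M=\pm1$ occurs if and only if the symbol $\{M,L\}$ is torsion in $K_2$ of its function field. The same construction shows that every rational Milnor algebra occurs, up to a smooth factor, in the character scheme of a hyperbolic knot. This disproves the conjecture that the universal character ring of a knot group is reduced.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

The $A$-polynomial was introduced by Cooper, Culler, Gillet, Long and Shalen \cite{CCGLS}. It defines a plane curve that records the boundary values of the $SL_2(\BC)$-representations of a knot group. They found that every component of this curve satisfies a condition in algebraic $K$-theory, and deduced that the edge polynomials of its Newton polygon are cyclotomic. The same condition was later proposed by Gukov and Su{\l}kowski \cite{GS} as a criterion for a plane curve to be quantizable. To our knowledge, it has been unknown whether there is any further restriction on the components; see \cite{CL} for the basic theory.

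In this paper we show that there is only one, and it is elementary. We also show that the character varieties of knots have far worse singularities than had been conjectured.

\subsection{The $A$-polynomial}
For a link $\Lambda\subset S^3$ let $\pi(\Lambda)=\pi_1(S^3\setminus\Lambda)$. Let $K$ be a knot with meridian $\mu$ and Seifert longitude $\lambda$. Consider the set of $(M,L)\in(\BC^*)^2$ for which there are a representation $\rho:\pi(K)\to SL_2(\BC)$ and a vector $v\neq0$ with $\rho(\mu)v=Mv$ and $\rho(\lambda)v=Lv$. Its Zariski closure has dimension one \cite{CCGLS}, and $A_K(M,L)$ is the reduced equation of the union of the one-dimensional components. We keep the abelian factor $L-1$.

For a field $F$, the group $K_2(F)$ is the quotient of $F^*\otimes_\BZ F^*$ by the elements $z\otimes(1-z)$. The class of $z\otimes w$ is denoted by $\{z,w\}$.

\subsection{Main Results}

\begin{thm}\label{A}
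For an irreducible curve $Z\subset(\BC^*)^2$ the following are equivalent.
\begin{enumerate}
\item[(a)] $Z$ is a component of $\{A_K=0\}$ for some knot $K\subset S^3$.
\item[(b)] $Z$ is a component of $\{A_K=0\}$ for some hyperbolic knot $K\subset S^3$.
\item[(c)] $Z$ is not one of the lines $M=\pm1$, and $\{M,L\}$ has finite order in $K_2(\BC(Z))$.
\end{enumerate}
Any finite set of such curves is realized by a single hyperbolic knot.
\end{thm}

The necessity of the $K_2$-condition is due to \cite{CCGLS}; the new part is (c)$\Rightarrow$(b). For example, $L+M-1$ divides the $A$-polynomial of a hyperbolic knot.

\subsection{The universal character ring}
The universal character ring of a group $\pi$ is the ring of invariant functions on the scheme $\mathrm{Hom}(\pi,SL_2)$ over $\BC$, and its spectrum is the character scheme \cite{LM}. For a $3$-manifold group it is the Kauffman bracket skein module at $t=-1$ \cite{PS}. In their work on the AJ conjecture, Le and Tran \cite{LT2} conjectured that it is reduced for every knot group. This holds for two-bridge knots, torus knots and some pretzel knots, see \cite{PS,LT2}, and the general case is listed as open in \cite{DKS}.

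Following Vakil \cite{Va}, we say that two complete local $\BC$-algebras have the same {\em type} if they become isomorphic after adjoining finitely many power series variables to each. The type of a scheme at a point is that of its completed local ring. Kapovich and Millson \cite{KM} proved that every type defined over $\BQ$ occurs for some closed $3$-manifold. Their construction gives no information about knots.

\begin{thm}\label{B}
Each of the following is the type of the character scheme of a hyperbolic knot in $S^3$ at an irreducible character:
\begin{enumerate}
\item[(a)] the type of $\mathrm{Hom}(\pi_1(Y),SL_2)$ at any $\BC$-point, where $Y$ is any closed connected orientable $3$-manifold;
\item[(b)] the Milnor algebra $\BC[[u_1,\dots,u_n]]/(\partial_1f,\dots,\partial_nf)$ of any $f\in\BQ[u_1,\dots,u_n]$ with an isolated critical point at $0$.
\end{enumerate}
\end{thm}

Taking $f=u^{k+1}$ we get hyperbolic knots for which the $(k-1)$-st power of the nilradical of the universal character ring is not zero. Hence the conjecture of Le and Tran is false. On the other hand, the theorem of Kapovich and Millson does not extend to knots in full.

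\begin{pro}\label{C}
The algebra $\BC[u_1,u_2,u_3]/(u_1,u_2,u_3)^2$ is not the type of the character scheme of any knot at an irreducible character.
\end{pro}

\subsection{The method}
In their calculation of the skein modules of two-bridge links, Le and Tran \cite{LT1}, following \cite{Le}, start from four handle-slide relations. A rotation of the rational tangle kills two of them and identifies the other two, so that one polynomial remains. We use a similar reduction to one polynomial, Lemma \ref{one}, for the trefoil and figure-eight relations, where it can also be checked directly. When two rational tangles are placed side by side, the relation between them reads $\eta_1P+\eta_2Q=0$ with scalars $\eta_i$ and matrices $P,Q$, and in general position it forces $\eta_1=\eta_2=0$. This lets us join the components of a link into a knot without disturbing its representations.

The tangle we use is that of Kinoshita and Terasaka \cite{KT}. Rational tangle replacements have been used before to produce epimorphisms and large character varieties \cite{ORS,CPY}. The function $W$ in Subsection \ref{net} is a sum of potentials of the kind introduced by Neumann and Zagier \cite{NZ}. Hyperbolicity comes from Kawauchi's imitation theory.

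\section{Proof of Theorems \ref{A}, \ref{B} and Proposition \ref{C}}

A {\em deformation} of $\rho:\pi\to SL_2(\BC)$ is a homomorphism $\pi\to SL_2(B)$ reducing to $\rho$, where $B$ is an Artinian local $\BC$-algebra with residue field $\BC$. The deformation functor is pro-represented by the completed local ring of $\mathrm{Hom}(\pi,SL_2)$ at $\rho$. A smooth morphism of pro-representable functors corresponds to adjoining power series variables \cite{Sch}, so it preserves the type. Over the irreducible characters, $\mathrm{Hom}(\pi,SL_2)$ is a principal $PGL_2$-bundle over the character scheme \cite{LM}, so the two schemes have the same type there.

Until Subsection \ref{proofA}, fix an algebraically closed field $\BF\supset\BC$ and $M\in\BF\setminus\{0,\pm1\}$, and let $x=M+M^{-1}$. A representation $\rho:\pi(\Lambda)\to SL_2(\BF)$ is {\em good} if its image is Zariski dense and all meridians have trace $x$. A deformation is {\em balanced} if all meridians have the same trace. For a knot, every deformation is balanced.

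Let $\Lambda=K_1\cup\dots\cup K_r$ be oriented and let $\rho$ be good. Choose longitudes $\lambda_i$, and let $L_i$ be the eigenvalue of $\rho(\lambda_i)$ on the $M$-eigenline of the corresponding meridian. The number
$$\CL(\rho)=M^{-w}\prod_iL_i,\qquad w=\sum_{i,j}\mathrm{lk}(\lambda_i,K_j),$$
does not depend on the $\lambda_i$. For a knot it is the eigenvalue of the Seifert longitude.

\subsection{One relation instead of four}
For a word $g$ in $a,b$, let $g^*$ be obtained by reading $g$ backwards and exchanging $a$ with $b$.

\begin{lemma}\label{one}
For every word $g$ there is $\Phi_g\in\BZ[X,Y]$ such that
$$g-g^*=\Phi_g(\tr a,\tr ab)\,(a-b)$$
for all $a,b\in SL_2$ with equal traces, over any commutative ring.
\end{lemma}

\begin{proof}
Put $X=\tr a=\tr b$ and $Y=\tr ab$. The identities
$$a+a^{-1}=b+b^{-1}=X,\qquad ab+ba=Xa+Xb+Y-X^2$$
rewrite $g$ as $c_1+c_2a+c_3b+c_4ab$ with $c_i\in\BZ[X,Y]$. They are invariant under $*$, which fixes $1$ and $ab$ and exchanges $a$ and $b$. Hence $g-g^*=(c_2-c_3)(a-b)$.
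\end{proof}

We need two cases. The relation of the trefoil gives
\begin{equation}\label{tref}
aba-bab=(\tr ab-1)(a-b).
\end{equation}
The relation of the figure-eight knot is $g=g^*$ with $g=ab^{-1}a^{-1}ba$, and
\begin{equation}\label{eight}
\Phi_g=Y^2-(X^2+1)Y+2X^2-1.
\end{equation}
Both can be checked on the matrices
\begin{equation}\label{riley}
a=\begin{pmatrix}M&1\\0&M^{-1}\end{pmatrix},\qquad b=\begin{pmatrix}M^{-1}&0\\Y-2&M\end{pmatrix}.
\end{equation}

\subsection{Joining two components}

\begin{lemma}\label{join}
Let $\Lambda$ be an oriented link with $r\ge2$ components and $\rho$ a good representation. There are an oriented link $\Lambda'$ with $r-1$ components and a good representation $\rho'$ of $\pi(\Lambda')$ with $\CL(\rho')=\CL(\rho)$. When $\BF=\BC$, the functors of balanced deformations of $\rho$ and $\rho'$ are isomorphic.
\end{lemma}

\begin{proof}
We use the same letter for a group element and its matrix, and write $g_0$ for the traceless part of $g$.

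{\em The new link.} Join two components by an embedded arc. A neighborhood of the arc is a ball meeting $\Lambda$ in two strands, which we draw vertically, the left one oriented down and the right one up. Replace them by the $4$-braid $\sigma_1^3\sigma_3^{-3}$, with the two middle ends joined at the top and also at the bottom. The new tangle connects the two upper ends to each other and the two lower ends to each other. Thus we get an oriented link $\Lambda'$ with $r-1$ components.

Let $G$ be the fundamental group of the part of $S^3\setminus\Lambda$ outside the ball. Let $a,b\in G$ be the meridians at the upper ends and $a',b'$ those at the lower ends, all taken as if the strands ran downwards. Then $\pi(\Lambda)=G/(a=a',\,b=b')$. Let $\sigma(p,q)=(pqp^{-1},p)$ be the Artin action, let $c$ be a new generator, and put
$$d=c^{-1},\qquad(a'',c_1)=\sigma^3(a,c),\qquad(c_2,b'')=\sigma^{-3}(d,b).$$
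The group $\pi(\Lambda')$ is generated by $G$ and $c$, with the additional relations
$$a'=a'',\qquad b'=b'',\qquad c_1c_2=1.$$
Here $c_1=(ac)a(ac)^{-1}$ and $c_2=(db)^{-1}b(db)$.

Suppose $a,b,c$ are matrices with equal traces. Then $c_1c_2=1$ is equivalent to $c_1+c_2=c+d$. By \eqref{tref}, this is
\begin{equation}\label{PQ}
\eta_1P+\eta_2Q=0,
\end{equation}
where
$$\eta_1=\tr ac-1,\quad\eta_2=\tr db-1,\quad P=(a-c)(ac)^{-1},\quad Q=(db)^{-1}(b-d).$$
If $\eta_1=\eta_2=0$, then $aca=cac$ and $bdb=dbd$. In that case $a''=a$, $b''=b$, and
\begin{equation}\label{PQ2}
P=c^{-1}(ca-ac),\qquad Q=c^{-1}(cb-bc).
\end{equation}

{\em The new representation.} We look for a matrix $c$ satisfying
\begin{equation}\label{c}
\det c=1,\qquad\tr c=\tr a,\qquad\eta_1=\eta_2=0,
\end{equation}
such that $1,a,b,c$ are linearly independent. Put $e=x^2/2-2\ne0$, $h=x^2/2-1$ and $z=\tr(a_0b_0)$. Given $\tr c=x$, the conditions \eqref{c} say that $a_0,b_0,c_0$ have Gram matrix
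$$\begin{pmatrix}e&z&-h\\z&e&h\\-h&h&e\end{pmatrix}$$
for the trace form on $sl_2(\BF)$. If $z\neq\pm e$, then $a_0,b_0$ span a non-degenerate plane, so such a $c_0$ exists. The determinant is a quadratic polynomial in $z$ with leading coefficient $-e$. Hence the required $c$ exists unless $z$ takes one of finitely many values.

By changing the arc we can replace $b$ by $gbg^{-1}$ for any $g\in\pi(\Lambda)$. The function $g\mapsto\tr(a_0\,gb_0g^{-1})$ is not constant on $SL_2(\BF)$, so it takes infinitely many values on the Zariski dense image of $\rho$. We can therefore choose the arc so that $c$ exists. Together with $\rho|_G$, it defines a good representation $\rho'$.

{\em Deformations.} The centralizer of $c$ in the matrix algebra is spanned by $1,c$. By \eqref{PQ2}, $P$ and $Q$ are linearly independent at $\rho'$. Thus, in a balanced deformation, \eqref{PQ} is equivalent to $\eta_1=\eta_2=0$. A balanced deformation of $\rho'$ is therefore a balanced deformation of $\rho$ together with a deformation of $c$ satisfying \eqref{c}. The differentials in $c$ of these four equations span the trace pairings with $1,a,b,c$, so they are independent. By Hensel's lemma the deformation of $c$ exists and is unique.

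{\em Longitudes.} Use diagrams and blackboard longitudes. Then $w$ is the writhe, which is the same for $\Lambda$ and $\Lambda'$. For each arc of the diagram choose an $M$-eigenvector of its Wirtinger generator. At a crossing, the conjugating matrix in the Wirtinger relation takes the vector of the outgoing under-arc to a multiple of the vector of the incoming one. The product of these multipliers over all crossings is $\prod L_i$.

Keep the old vectors outside the ball, and use the same vector on the two middle arcs, both of which carry the matrix $c$. The old crossings keep their multipliers. The three crossings of $\sigma_1^3$ contribute the blackboard longitude eigenvalue of a trefoil, and those of $\sigma_3^{-3}$ contribute that of its mirror image. In both trefoil representations the product of the two generators has trace $1$, so its cube is $-1$. These eigenvalues are therefore $-M^3$ and $-M^{-3}$, in some order. Their product is $1$, so $\CL(\rho')=\CL(\rho)$.
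\end{proof}

\subsection{From surgery to cabling}
Let $K_0\subset S^3$ be an oriented knot or the empty set. Let $Y$ be obtained from $S^3\setminus K_0$ by integral surgery on a non-empty framed link $C$. Let $\rho:\pi_1(Y)\to SL_2(\BF)$ be a representation. If $K_0\neq\emptyset$, assume that its meridian and Seifert longitude have a common eigenvector with eigenvalues $M$ and $L$.

\begin{lemma}\label{cable}
There are an oriented link $\Lambda\subset S^3$ and a good representation $\rho'$ of $\pi(\Lambda)$ with the following properties. If $K_0\neq\emptyset$, then $\CL(\rho')=L$. If $K_0=\emptyset$ and $\BF=\BC$, then the functor of balanced deformations of $\rho'$ is smooth over the deformation functor of $\rho$.
\end{lemma}

\begin{proof}
First, every $g\in SL_2(\BF)$ is a product $a_1\cdots a_6$ of matrices of trace $x$ that generate a Zariski dense subgroup. Indeed, choose $h_1$ of trace $3$, and a general conjugate $h_2$ of it. Then $h_1,h_2$ have no common eigenvector, so they generate a Zariski dense subgroup, and $h_3=h_2^{-1}h_1^{-1}g$ has trace different from $\pm2$. By \eqref{riley}, each $h_i$ is a product of two matrices of trace $x$.

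Let $\Lambda$ consist of $K_0$ and of six parallel copies, along the framing, of each component of $C$. Orient three copies each way. The exterior of $\Lambda$ is obtained from that of $K_0\cup C$ by attaching, for each component of $C$, the product of a six-holed disk and a circle. The circle is the framing curve, and the boundary of the disk is the meridian.

The representation of $\pi(K_0\cup C)$ induced by $\rho$ kills the framing curves. Extend it over each product by sending the circle to $1$, and the six holes to matrices $a_1,\dots,a_6$ as above whose product is the image of the meridian. This gives a good $\rho'$. Take the Seifert longitude on $K_0$ and the framing curves on the other components. Then $w=0$ by the choice of orientations, so $\CL(\rho')=L$.

Now let $K_0=\emptyset$ and $\BF=\BC$. In a deformation of $\rho'$ over $B$, the matrices $a_i$ generate the algebra $M_2(B)$, by Burnside's theorem and Nakayama's lemma. The framing curve commutes with them. So it is a scalar of square $1$ reducing to $1$, and hence equals $1$. A balanced deformation of $\rho'$ therefore consists of a deformation of $\rho$, a deformation of $x$, and, for each component of $C$, six matrices of that trace with a prescribed product.

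The trace is a submersion at non-central matrices. It remains to show that multiplication is a submersion on the product of the six conjugacy classes. Put $p_i=a_1\cdots a_i$ and $p_0=1$. After right translation, the image of the differential is spanned by the vectors $\Ad_{p_{i-1}}\xi-\Ad_{p_i}\xi$ with $\xi\in sl_2$. A vector orthogonal to all of them commutes with all $p_i$, hence is zero.
\end{proof}

We use the following result of Kawauchi. {\em For every knot $K$ there are a hyperbolic knot $K^*$ and an epimorphism $\pi(K^*)\to\pi(K)$ that preserves the meridian and the longitude and has perfect kernel.} Here $K^*$ is an almost identical imitation of $K$ with hyperbolic exterior \cite{Ka2}. The kernel is perfect because an imitation map lifts to a homology equivalence over every covering \cite{Ka1}.

\begin{corollary}\label{knot}
In Lemma \ref{cable} one can take $\Lambda$ to be a hyperbolic knot.
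\end{corollary}

\begin{proof}
Apply Lemma \ref{join} until a knot $K$ is reached, and pull the representation back to $\pi(K^*)$. This does not change $\CL$. A deformation of the pull-back maps the kernel of $\pi(K^*)\to\pi(K)$ into the kernel of $SL_2(B)\to SL_2(\BC)$. The first group is perfect and the second is nilpotent, so the deformation factors through $\pi(K)$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}\label{proofA}
Let $\BF$ be an algebraic closure of $\BC(Z)$, so that $M,L\in\BF^*$. We need two standard facts.

First, $K_2(\BF)$ is torsion-free, and the kernel of $K_2(\BC(Z))\to K_2(\BF)$ is torsion \cite{BT}. Second, stabilization gives an isomorphism $H_2(SL_2(\BF);\BZ)\cong K_2(\BF)$, where $SL_2(\BF)$ is regarded as a discrete group \cite{Mat,SW}. Under it, the class of the torus $T$ with holonomy
\begin{equation}\label{hol}
\mu\mapsto\diag(M,M^{-1}),\qquad\lambda\mapsto\diag(L,L^{-1})
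\end{equation}
is $\pm2\{M,L\}$, see \cite[\S8]{Mi}. Since oriented bordism agrees with homology in degree $2$, we obtain:

\smallskip
$(*)$ {\em $\{M,L\}$ has finite order in $K_2(\BC(Z))$ if and only if $T$ bounds a compact connected oriented $3$-manifold $N$ such that \eqref{hol} extends to $\pi_1(N)\to SL_2(\BF)$.}
\smallskip

Assume (a). The variety of pairs (representation, common peripheral eigenvector) has an $\BF$-point over the generic point of $Z$. Thus $\pi(K)$ has a representation over $\BF$ with peripheral eigenvalues $(M,L)$. One of $M,L$ is non-constant, so after conjugation the representation restricts to \eqref{hol}. By $(*)$ the symbol has finite order. If $M=\pm1$, the meridian is central, so the whole image is central and $L=1$. This is impossible on a curve. Hence (c) holds.

Assume (c), and take $N$ from $(*)$. Fill $N$ along $\mu$. By the Lickorish--Wallace theorem, the result is integral surgery on a link $C\subset S^3$, and the core of the filling can be isotoped to a knot $K_0\subset S^3\setminus C$. Then $N$ is obtained from the exterior of $K_0$ by surgery on $C$. The curve $\mu$ is a meridian of $K_0$, and $\lambda$ is a longitude.

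Adding a $\pm1$-framed meridian of $K_0$ to $C$ leaves $N$ unchanged and shifts the framing number of $\lambda$ by $\pm1$. We may therefore assume that $C\neq\emptyset$ and that $\lambda$ is the Seifert longitude. After taking the mirror image if necessary, $(\mu,\lambda)$ has the standard orientation.

Since $M\ne\pm1$, Corollary \ref{knot} gives a hyperbolic knot $K$ and a representation $\pi(K)\to SL_2(\BF)$ with peripheral eigenvalues $(M,L)$. The representation and the eigenvector are defined over the function field of a curve dominating $Z$. Evaluating them at points of that curve shows that $Z\subset\{A_K=0\}$. This proves (b), which clearly implies (a).

Finally, the group of a connected sum maps onto the group of each summand, preserving the meridian and the longitude. The last assertion follows by taking a connected sum and applying Kawauchi's result. \qed

\subsection{A manifold with prescribed critical locus}\label{net}
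Let $f$ be as in Theorem \ref{B}(b), let $\fm=(u_1,\dots,u_n)\subset\BC[[u]]$, and let $J(f)=(\partial_1f,\dots,\partial_nf)$.

We may assume $f=f_2+f_3$, with $f_k$ homogeneous of degree $k$. To see this, drop the constant term, and suppose $f$ has a term $u_iu_jr$ with $\deg r\ge2$. Replace it by $zr+z'(z-u_iu_j)$, where $z,z'$ are new variables. The new polynomial equals $f+(z-u_iu_j)(z'+r)$, so it has the same Milnor algebra. Repeating this removes all terms of degree at least $4$.

Choose $\nu\ge3$ with $\fm^{\nu}\subset\fm J(f)$, and put $f_k=0$ for $k\ne2,3$. By Nakayama's lemma,
\begin{equation}\label{det}
\tilde f\equiv f\pmod{\fm^{\nu+1}}\quad\text{implies}\quad J(\tilde f)=J(f).
\end{equation}

Let $E$ be the exterior of the figure-eight knot.

\begin{lemma}\label{gadget}
There are a root of unity $\zeta$ of order $p\ge3$ and a representation $r_\theta:\pi_1(E)\to SL_2(\BC[[\theta]])$ with the following properties.
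\begin{enumerate}
\item[(a)] The meridian and the longitude are diagonal, with upper left entries $\zeta e^\theta$ and $L_0e^{v(\theta)}$. Here $L_0\neq\pm1$, and $v=v_1\theta+v_2\theta^2+\cdots$ with $v_1v_2\ne0$.
\item[(b)] Every deformation of $r_0$ over $B$ is conjugate, by a matrix reducing to $1$, to $r_\theta$ for a unique nilpotent $\theta\in B$.
\end{enumerate}
\end{lemma}

\begin{proof}
The discriminant of \eqref{eight} in $Y$ is $(X^2-1)(X^2-5)$. Suppose $(\zeta+\zeta^{-1})^2\notin\{1,4,5\}$. Then \eqref{eight} has a simple root at $X=\zeta+\zeta^{-1}$, which extends uniquely to a power series in $\theta$ when $M=\zeta e^\theta$. Define $r_\theta$ by \eqref{riley}, conjugated so that $a$ is diagonal. The representation $r_0$ is irreducible.

In any deformation of $r_0$, suitable eigenvectors of $a$ and $b$ form a basis in which $a,b$ have the form \eqref{riley}. As $a-b$ has a unit entry, Lemma \ref{one} shows that the group relation is equivalent to $\Phi_g=0$. This gives (b).

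The longitude eigenvalue satisfies $L+L^{-1}=M^4-M^2-2-M^{-2}+M^{-4}$, see \cite{CCGLS}. So on each branch $d\log L/d\log M$ is a non-constant algebraic function of $M$. Hence (a) holds for all but finitely many $\zeta$.
\end{proof}

\begin{lemma}\label{waring}
There are linear forms $\ell_j=\sum_{i=1}^na_{ij}u_i$ with $a_{ij}\in p\BZ$ and signs $\ve_j$, $1\le j\le m$, and an integer $D>0$, such that $\sum_j\ve_j\ell_j^k=Df_k$ for $1\le k\le\nu$.
\end{lemma}

\begin{proof}
Consider the vectors $(\ell,\ell^2,\dots,\ell^\nu)$ with $\ell\in(p\BZ)^n$. A linear functional vanishing on them gives a polynomial in $\ell$ that vanishes on a lattice, so all its homogeneous parts vanish. Since $k$-th powers span $\Sym^k\BQ^n$, the functional is zero. Thus $(f_1,\dots,f_\nu)$ is a rational combination of these vectors. Now clear denominators, allowing repetitions among the $\ell_j$.
\end{proof}

Let $V(\theta)=\int_0^\theta v$ and $W(u)=\sum_j\ve_jV(\ell_j(u))$. Then
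$$W\equiv D\left(\tfrac12v_1f_2+\tfrac13v_2f_3\right)\pmod{\fm^{\nu+1}}.$$
After multiplying all variables by $3v_1/(2v_2)$, the right side becomes a non-zero multiple of $f$. By \eqref{det},
\begin{equation}\label{milnor}
\BC[[u]]/J(W)\cong\BC[[u]]/J(f).
\end{equation}

\begin{lemma}\label{closed}
There are a closed connected orientable $3$-manifold $Y$ and a point $\rho$ at which $\mathrm{Hom}(\pi_1(Y),SL_2)$ has the type of $\BC[[u]]/J(W)$.
\end{lemma}

\begin{proof}
Put $a_{00}=p$, $a_{0j}=1$ for $j\ge1$, and $a_{i0}=0$ for $i\ge1$. Take pieces $U_0,\dots,U_n$ and $U'_0,\dots,U'_m$, each the product of a compact planar surface and a circle. Denote the circles by $h_i$ and $k_j$ respectively. Join $U_i$ to $U'_j$ along $|a_{ij}|$ tori. If $s$ is the sign of $a_{ij}$, then on each of these tori we identify the boundary curve of the surface in $U_i$ with $k_j^s$, and the boundary curve of the surface in $U'_j$ with $h_i^s$. In the bases (boundary curve, circle), every such gluing has determinant $-1$, so the result is orientable.

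For $j\ge1$, give $U'_j$ one more boundary torus, and attach a copy $E_j$ of $E$ there. Identify the boundary curve of the surface with the inverse meridian of $E_j$, and $k_j$ with the $\ve_j$-th power of the longitude. These tori separate, so the closed manifold $Y$ is orientable. It is connected, because every variable occurs in some $\ell_j$.

Consider representations of the pieces that are diagonal on the $U_i$ and $U'_j$, and equal to $r_{\theta_j}$ on $E_j$. Let $\alpha_i$ and $\beta_j$ be the upper left entries of $h_i$ and $k_j$. These data define representations that agree on all the tori exactly when
\begin{equation}\label{system}
\alpha_0^p=1,\qquad
\prod_{i=0}^n\alpha_i^{a_{ij}}=\zeta e^{\theta_j},\quad \beta_j=\big(L_0e^{v(\theta_j)}\big)^{\ve_j}\ \ (j\ge1),\qquad
\prod_{j=0}^m\beta_j^{a_{ij}}=1\ \ (i\ge0).
\end{equation}
A solution over $\BC$ is given by $\alpha_i=\zeta$, by $\theta_j=0$ and $\beta_j=L_0^{\ve_j}$ for $j\geq1$, and by a root $\beta_0\neq\pm1$ of $\beta_0^p\beta_1\cdots\beta_m=1$. Here we use $\sum\ve_j\ell_j=0$, that $p\mid a_{ij}$ for $i\ge1$, and that $p\ge3$. Gluing by the identity matrix along each torus gives a representation $\rho$ of $\pi_1(Y)$.

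In a deformation of this solution we have $\alpha_0=\zeta$, and we can write $\alpha_i=\zeta e^{u_i}$ for $i\geq1$. Then $\theta_j=\ell_j(u)$, and all the $\beta_j$, including $\beta_0$, are uniquely determined by $u$. The remaining equations are
$$\sum_{j\ge1}\ve_ja_{ij}\,v(\ell_j(u))=\partial_iW=0,\qquad1\le i\le n.$$
So the deformations of the solution are pro-represented by $\BC[[u]]/J(W)$.

Now take a deformation of $\rho$. The circle of each product piece is central in the group of that piece and has distinct eigenvalues at $\rho$. Hence the deformation can be diagonalized on that piece by a matrix reducing to $1$. On $E_j$ it can be conjugated to some $r_{\theta_j}$, by Lemma \ref{gadget}. After these changes of basis, each gluing matrix reduces to $1$ and conjugates a diagonal matrix with residually distinct eigenvalues to a diagonal matrix. It is therefore diagonal, and \eqref{system} holds.

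Thus taking eigenvalues maps deformations of $\rho$ to deformations of the solution of \eqref{system}. Every deformation of $\rho$ is built from such a solution, diagonal gluing matrices, and one overall conjugation, and any such data give a deformation. Given a lift of the solution along a surjection $B'\to B$, the gluing matrices and the conjugating matrix can be lifted freely. So the map is smooth.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
For (a), present $Y$ by integral surgery on a non-empty link, and apply Corollary \ref{knot} with $K_0=\emptyset$, $\BF=\BC$ and $M=2$. We get a hyperbolic knot and a representation $\rho'$ whose deformation functor is smooth over that of $\rho$. Since $\rho'$ is irreducible, the character scheme has the same type at its character. Part (b) follows from (a), Lemma \ref{closed} and \eqref{milnor}. \qed

\subsection{Proof of Proposition \ref{C}}
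Let $X$ be a knot exterior and $\rho$ an irreducible representation. Cohomology is taken with coefficients in $sl_2(\BC)$, twisted by $\Ad\rho$. Write the completed local ring at $\rho$ as a quotient of the power series ring on its tangent space, which is the space of cocycles. By the standard obstruction theory \cite{GM}, the quadratic parts of the relations form the space
$$\mathcal Q=\{\,\xi\mapsto\varphi([\xi\cup\xi])\ :\ \varphi\in H^2(X)^*\}\subset\Sym^2H^1(X)^*.$$
If the ring had the type in the statement, we would have $\mathcal Q=\Sym^2U$ for a $3$-dimensional subspace $U\subset H^1(X)^*$.

Let $j:H^1(X,\partial X)\to H^1(X)$ be the natural map. The meridian is not central, so $\dim H^0(\partial X)=1$ and $\dim H^1(\partial X)=2$. By Poincar\'e duality, the image of $H^1(X)$ in $H^1(\partial X)$ is a line. Hence the image of $j$ has codimension one, and $U'=j^*U$ has dimension $k\ge2$.

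Duality also identifies $H^2(X)^*$ with $H^1(X,\partial X)$. On this space consider the trilinear form
$$\tau(\xi_1,\xi_2,\xi_3)=\int_X\tr(\xi_1\cup[\xi_2\cup\xi_3]).$$
It is symmetric, because both the cup product in degree one and the form $\tr(a[b,c])$ are alternating. Its contractions $\tau(\xi,\cdot,\cdot)$ make up $j^*\mathcal Q=\Sym^2U'$. By symmetry, $\tau(\xi,\cdot,\cdot)=0$ whenever $\xi$ is annihilated by $U'$. So the contractions form a space of dimension at most $k$. This gives $k(k+1)/2\le k$, a contradiction. \qed

\begin{remark}
For every root of unity $\zeta$, the curve $L=1-M/\zeta$ satisfies condition (c) of Theorem \ref{A}, since $\{M,L\}=\{\zeta,L\}$. Hence every root of unity is a root of an edge polynomial of the $A$-polynomial of a hyperbolic knot in $S^3$. Chesebro \cite{Ch} had realized all roots of unity by $3$-manifolds with torus boundary.
\end{remark}

\begin{remark}
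Theorem \ref{A} describes the factors of $A$-polynomials; it does not say which products of them are whole $A$-polynomials. Theorem \ref{B} and Proposition \ref{C} do not classify all types that occur, and we do not know whether $f$ can be allowed a non-isolated critical point. We also make no claim about reducedness for knots without closed essential surfaces.
\end{remark}

\begin{thebibliography}{CCGLS}

\bibitem[BT]{BT} H. Bass and J. Tate, {\em The Milnor ring of a global field}, Algebraic $K$-theory II, Lecture Notes in Math. {\bf 342}, Springer, 1973, 349--446.

\bibitem[Ch]{Ch} E. Chesebro, {\em All roots of unity are detected by the $A$-polynomial}, Algebr. Geom. Topol. {\bf 5} (2005), 207--217.

\bibitem[CPY]{CPY} P. Choi, J. Porti and S. Yoon, {\em Knots with large character varieties}, preprint, 2026.

\bibitem[CCGLS]{CCGLS} D. Cooper, M. Culler, H. Gillet, D. Long and P. Shalen, {\em Plane curves associated to character varieties of $3$-manifolds}, Invent. Math. {\bf 118} (1994), 47--84.

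\bibitem[CL]{CL} D. Cooper and D. Long, {\em Remarks on the $A$-polynomial of a knot}, J. Knot Theory Ramifications {\bf 5} (1996), 609--628.

\bibitem[DKS]{DKS} R. Detcherry, E. Kalfagianni and A. Sikora, {\em Kauffman bracket skein modules of small $3$-manifolds}, arXiv:2305.16188.

\bibitem[GM]{GM} W. Goldman and J. Millson, {\em The deformation theory of representations of fundamental groups of compact K\"ahler manifolds}, Publ. Math. IH\'ES {\bf 67} (1988), 43--96.

\bibitem[GS]{GS} S. Gukov and P. Su{\l}kowski, {\em A-polynomial, B-model, and quantization}, J. High Energy Phys. (2012), no.~2, 070.

\bibitem[KM]{KM} M. Kapovich and J. Millson, {\em On representation varieties of $3$-manifold groups}, Geom. Topol. {\bf 21} (2017), 1931--1968.

\bibitem[Ka1]{Ka1} A. Kawauchi, {\em An imitation theory of manifolds}, Osaka J. Math. {\bf 26} (1989), 447--464.

\bibitem[Ka2]{Ka2} A. Kawauchi, {\em Almost identical imitations of $(3,1)$-dimensional manifold pairs}, Osaka J. Math. {\bf 26} (1989), 743--758.

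\bibitem[KT]{KT} S. Kinoshita and H. Terasaka, {\em On unions of knots}, Osaka Math. J. {\bf 9} (1957), 131--153.

\bibitem[Le]{Le} T. T. Q. Le, {\em The colored Jones polynomial and the $A$-polynomial of knots}, Adv. Math. {\bf 207} (2006), 782--804.

\bibitem[LT1]{LT1} T. T. Q. Le and A. T. Tran, {\em The Kauffman bracket skein module of two-bridge links}, Proc. Amer. Math. Soc. {\bf 142} (2014), 1045--1056; arXiv:1111.0332.

\bibitem[LT2]{LT2} T. T. Q. Le and A. T. Tran, {\em On the AJ conjecture for knots}, Indiana Univ. Math. J. {\bf 64} (2015), 1103--1151.

\bibitem[LM]{LM} A. Lubotzky and A. Magid, {\em Varieties of representations of finitely generated groups}, Mem. Amer. Math. Soc. {\bf 58} (1985), no.~336.

\bibitem[Mat]{Mat} H. Matsumoto, {\em Sur les sous-groupes arithm\'etiques des groupes semi-simples d\'eploy\'es}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 2} (1969), 1--62.

\bibitem[Mi]{Mi} J. Milnor, {\em Introduction to algebraic $K$-theory}, Ann. of Math. Studies {\bf 72}, Princeton Univ. Press, 1971.

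\bibitem[NZ]{NZ} W. Neumann and D. Zagier, {\em Volumes of hyperbolic three-manifolds}, Topology {\bf 24} (1985), 307--332.

\bibitem[ORS]{ORS} T. Ohtsuki, R. Riley and M. Sakuma, {\em Epimorphisms between $2$-bridge link groups}, Geom. Topol. Monogr. {\bf 14} (2008), 417--450.

\bibitem[PS]{PS} J. Przytycki and A. Sikora, {\em On skein algebras and $Sl_2(\BC)$-character varieties}, Topology {\bf 39} (2000), 115--148.

\bibitem[SW]{SW} C.-H. Sah and J. Wagoner, {\em Second homology of Lie groups made discrete}, Comm. Algebra {\bf 5} (1977), 611--642.

\bibitem[Sch]{Sch} M. Schlessinger, {\em Functors of Artin rings}, Trans. Amer. Math. Soc. {\bf 130} (1968), 208--222.

\bibitem[Va]{Va} R. Vakil, {\em Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. {\bf 164} (2006), 569--590.

\end{thebibliography}

\end{document}
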